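\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Pb}{\overline{\mathcal P}}
\newcommand{\X}{\mathcal X}
\newcommand{\B}{\mathcal B}
\newcommand{\J}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\LL}{\mathbb L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lt}{lt}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Mirror symmetry for compactified Picard stacks over $\Mb_g$}
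\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a topological mirror symmetry for compactified Picard stacks of every degree. The stringy Hodge class in degree $d$, twisted by the $w$-th power of the natural gerbe, is symmetric in $d$ and $w$. In fact it depends only on $\gcd(d,w,g-1)$ and on one parity. As a consequence, all fine compactified universal Jacobians of a given type have the same Chen--Ruan cohomology as graded Hodge structures. This answers a question of Pandharipande, Petersen, Schmitt and Wood.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the way in which the compactified Picard stack $\Pb_{d,g}\to\Mb_g$ depends on the degree $d$.

These stacks come from Caporaso's compactification $\overline P_{d,g}$ of the universal Picard variety \cite{cap}. If $\gcd(d-g+1,2g-2)=1$, then $\Pb_{d,g}$ is a smooth proper Deligne--Mumford stack, and it parametrizes N\'eron models \cite{capneron}. Melo \cite{melo} treated arbitrary $d$. She showed that the stack $\overline{\mathcal G}_{d,g}$ of balanced line bundles is a $\mathbb G_m$-gerbe over $\Pb_{d,g}$, and that both representability and the N\'eron property fail in the non-coprime degrees.

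For large $g$ the varieties $\overline P_{d,g}$ and $\overline P_{d',g}$ are not birational unless $d'\equiv\pm d$ modulo $2g-2$ (see \cite{bfv}). Nevertheless, the rational cohomology of a fine compactified universal Jacobian depends neither on the degree nor on the stability condition \cite{msv,bmsy,ppsw}; see \cite{wu} for intersection cohomology. The derived category does not depend on them either (see \cite[\S1.3]{ppsw}), so the total dimension of the Chen--Ruan cohomology is also constant. Pandharipande, Petersen, Schmitt and Wood ask whether the same is true of the \emph{graded} Chen--Ruan cohomology \cite[Question B]{ppsw}.

We answer this question by proving a symmetry which involves all degrees and uses Melo's gerbe. Let $E(d,w)$ be the stringy class of $\Pb_{d,g}$, twisted by the $w$-th power of the gerbe. It lies in a completed Grothendieck ring of Hodge structures (see sections \ref{stringy} and \ref{models}). In the coprime degrees $E(d,0)$ is the class of the Chen--Ruan cohomology. Put
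\begin{equation}\label{inv}
\delta(d,w):=\gcd(d,w,g-1),\qquad
\epsilon(d,w):=\frac{d\,w\,(g-1)}{\delta(d,w)^3}\bmod 2 .
\end{equation}
Our main result, Theorem \ref{main}, is that \emph{$E(d,w)$ depends only on $\delta(d,w)$ and $\epsilon(d,w)$}. In particular
$$E(d,w)=E(w,d)\qquad\text{for all }d,w\in\Z .$$

It follows that all fine compactified universal Jacobians over $\Mb_g$ have isomorphic graded Chen--Ruan cohomology, Hodge structures included (Corollary \ref{CR}). Moreover every $\Pb_{d,g}$, however singular its moduli space, has this same class after a suitable twist (Corollary \ref{twist}). Without a twist, this happens exactly when $\gcd(d,g-1)=1$. For even $g$ that condition is weaker than the Deligne--Mumford condition. The parity $\epsilon$ cannot be dropped (Proposition \ref{sharp}).

The theorem holds for any family of stable curves over a normal crossings pair. We deduce a statement on relatively minimal models of the Picard varieties of an arbitrary family of smooth curves, with no hypothesis on how it degenerates (Corollary \ref{klt}).

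The proof goes as follows. We write $E(d,w)$ as a sum over leading terms of arcs in $\Mb_g$. In section \ref{neron} we show that $d$ and $w$ enter this sum only through local systems with finite monodromy, built on the components of N\'eron models. In section \ref{duality} we compute their characters by Poincar\'e duality on surface bundles over the $2$-torus.

Mirror symmetry for gerbe-twisted stringy invariants was formulated by Hausel and Thaddeus \cite{ht}. The idea of proving it arc by arc, through a local duality, is due to Groechenig, Wyss and Ziegler \cite{gwz}, who used $p$-adic integration. Loeser and Wyss \cite{lw} gave a motivic version, and Carocci, Orecchia and Wyss \cite{cow} used the gerbe to treat sheaves of non-coprime degree on del Pezzo surfaces. The exchange of degree and weight appears for Higgs bundles in the work of P\u adurariu and Toda \cite{pt}. Our Lemma \ref{lattice} is a topological counterpart of Lichtenbaum's theorem on curves over $p$-adic fields \cite{li}, and the parity $\epsilon$ reflects the deficient places of Poonen and Stoll \cite{ps}.

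\subsection{Preliminaries and notation}

We work over $\C$, and $g\ge2$ unless stated otherwise. Deligne--Mumford stacks are separated, and their connected components are of finite type.

\subsubsection{Hodge classes}\label{hodge}

Let $F:=\Q(\mu_{2g-2})$. Consider the Grothendieck ring of graded-polarizable mixed Hodge structures with coefficients in $F$, and let $\LL:=[F(-1)]$. We adjoin a sufficiently divisible root of $\LL$, and complete so as to allow sums whose weights tend to $-\infty$.

If $V$ is an $F$-local system with finite monodromy on a Deligne--Mumford stack $Z$, we write
$$[Z,V]:=\sum_i(-1)^i[H^i_c(Z,V)].$$
This class is additive over stratifications. It can be computed by the Leray spectral sequence of any morphism, since one may stratify by quotients of varieties by finite groups and apply \cite{saito}.

\subsubsection{Inertia stacks and gerbes}\label{inertia}

The inertia stack $I\X$ of $\X$ parametrizes points $x$ with an automorphism $\gamma$. If $\gamma$ acts on a vector space $T$ with eigenvalues $e^{2\pi i\theta_j}$, where $0\le\theta_j<1$, then $\age(\gamma\,|\,T):=\sum\theta_j$. For $\X$ smooth and proper, the Chen--Ruan cohomology is
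$$H^k_{CR}(\X):=\bigoplus_S H^{k-2\age S}(S,\Q)(-\age S),\qquad k\in\Q .$$
Here $S$ runs over the components of $I\X$, and $\age S$ is the age on $T_\X$.

Let $\alpha$ be a $\mu_{2g-2}$-gerbe on $\X$. The lifts of $\gamma$ to $\alpha$ form a $\mu_{2g-2}$-torsor on $I\X$. We denote by $\cL$ the associated $F$-local system of rank one. It depends only on the $\mathbb G_m$-gerbe induced by $\alpha$. A loop in $I\X$ sweeps out a $2$-torus in $\X$, and the holonomy of $\cL$ along the loop is the value of $\alpha\in H^2(\X,\mu_{2g-2})$ on that torus.

\subsection{Compactified Picard stacks and their gerbe}\label{picard}

Let $\mathcal T_d\to\Mb_g$ be the $\mathbb G_m$-rigidification of the stack of torsion-free sheaves of rank one and degree $d$ on stable curves. These sheaves correspond to line bundles on quasistable curves having degree one on each exceptional component \cite{ep}. The stack $\Pb_{d,g}$ is open in $\mathcal T_d$. A \emph{fine compactified universal Jacobian} is an open substack of $\mathcal T_d$ which consists of simple sheaves and is proper over $\Mb_g$. The definition over $\Mb_{g,n}$ is the same. These stacks are classified in \cite{fpv}.

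Scalar automorphisms of a line bundle $L$ on a quasistable curve $C$ act on the Deligne pairing $\langle L,\omega_C\rangle$ with weight $2g-2$. So the pairs $(C,L)$ endowed with a trivialization of $\langle L,\omega_C\rangle$ form a $\mu_{2g-2}$-gerbe $\alpha$ on $\mathcal T_d$. Over $\Pb_{d,g}$ it induces the $\mathbb G_m$-gerbe $\overline{\mathcal G}_{d,g}$.

We will use the following local description, from \cite{cmkv}. Let $I$ be a torsion-free sheaf of rank one on $C$, and let $t_e$ be the smoothing parameter of a node $e$. The deformation space of $(C,I)$ is smooth. It is obtained from that of $C$ by substituting $t_e=x_ey_e$ at each node where $I$ is not free, and adding further free coordinates. The torus $T=\operatorname{Aut}(I)/\mathbb G_m$ acts faithfully, with opposite weights on $x_e$ and $y_e$, and fixes all the other coordinates.

\section{Stringy classes and leading terms of arcs}\label{stringy}

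By a \emph{pair} $(\X,D)$ we mean a smooth connected Deligne--Mumford stack with a reduced normal crossings divisor. We put $\X^\circ:=\X\setminus D$. A \emph{weight} is a $\Q$-divisor $A$ with support $D$ and positive coefficients.

\begin{defi}
A \emph{leading term} in $(\X,D)$ is a quadruple $z=(x,\gamma,\ell,v)$. Here $(x,\gamma)\in I\X$, and for each branch $b$ of $D$ at $x$ we are given a number $\ell_b\in\Q_{>0}$ and a nonzero normal vector $v_b$ to $b$. We require
$$\ell_{\gamma b}=\ell_b,\qquad \gamma(v_b)=e^{-2\pi i\ell_b}\,v_{\gamma b}.$$
If $a_b$ is the coefficient of $b$ in a weight $A$, we put
$$\nu(z):=\age\big(\gamma\,|\,T_\X(-\log D)_x\big)-\sum_b a_b\ell_b .$$
\end{defi}

Stratify $I\X$ by the number of branches. Leading terms form a smooth stack $\Lambda\X$. Each of its countably many components is a torus torsor over a finite \'etale cover of a stratum. The function $\nu$ is constant on components, and only finitely many components have $\nu$ above a given bound.

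\begin{defi}
Given a weight $A$, a $\mu_{2g-2}$-gerbe on $\X$ and $w\in\Z$, the \emph{twisted stringy class} is
$$E(\X,A,w):=\sum_{Z\in\pi_0(\Lambda\X)}\LL^{\nu(Z)}\,[Z,\cL^w].$$
\end{defi}

\begin{lem}\label{orb}
We have $E(\X,D,w)=\sum_{S\in\pi_0(I\X)}\LL^{\age S}\,[S,\cL^w]$.
\end{lem}

\begin{proof}
We work over a connected stratum of $I\X$. Let $O$ be the local system of $\gamma$-orbits of branches, and let $r=|O|$.

If $o\in O$ has $k$ elements, then $\gamma^k$ acts on each of its normal lines by some $e^{2\pi i\theta_o}$, with $0\le\theta_o<1$. The age of $\gamma$ on the sum of these lines is $\theta_o+(k-1)/2$. On the corresponding part of $T_\X(-\log D)$, which is a permutation representation, it is $(k-1)/2$.

The admissible values of $\ell$ on $o$ are given by $k\ell=1-\theta_o+j_o$ with $j_o\in\Z_{\ge0}$. For each of them, the admissible vectors $(v_b)_{b\in o}$ form a $\C^*$-torsor. Hence
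$$\nu=\age(\gamma\,|\,T_\X)-r-\sum_o j_o.$$
The permutation representation on the tuples $(j_o)$ of sum $n$ is $\operatorname{Sym}^nF^O$. So the fibres of $\Lambda\X\to I\X$ contribute $\LL^{\age(\gamma|T_\X)}$ times
$$\Big(\sum_i(-1)^i\,[\textstyle\bigwedge^iF^O]\,\LL^{r-i}\Big)\Big(\displaystyle\sum_n[\operatorname{Sym}^nF^O]\,\LL^{-r-n}\Big).$$
This product is $1$, by exactness of the Koszul complex.
\end{proof}

\subsection{Arcs and loops}\label{arcs}

Let $K$ be the field of germs of meromorphic functions of $t$ at $0$. An \emph{arc} is a $K$-point of $\X^\circ$ which extends to $\X$ after a substitution $t=s^N$. In a chart it is a germ $h(s)$ satisfying $h(e^{-2\pi i/N}s)=\gamma h(s)$ for some $\gamma$. If $x_b$ is an equation of the branch $b$, then
$$x_b(h(s))=v_b\,s^{N\ell_b}+\cdots,$$
and this defines a leading term $\lt(h)$. Every leading term arises in this way, as one sees in coordinates which linearize $\gamma$.

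Let $p:(\X,D_\X)\to(\B,D)$ be a morphism with $p^{-1}(D)=D_\X$ as sets. The equations of the branches of $D$ pull back to units times monomials. So $p$ induces a morphism $\Lambda\X\to\Lambda\B$, compatible with $\lt$.

A leading term also determines a loop in the real oriented blow-up of $\X$ along $D$. This is the path $r\mapsto(x,\arg(e^{-2\pi ir\ell}v))$, for $0\le r\le1$, closed up by $\gamma$. The blow-up is homotopy equivalent to $\X^\circ$. Thus points of $\Lambda\X$ give loops in $\X^\circ$, and loops in $\Lambda\X$ give $2$-tori in $\X^\circ$, compatibly with $p$. The loop of $\lt(h)$ is homotopic to the restriction of $h$ to a small circle. In $\X$ these tori are the ones considered in \ref{inertia}.

\begin{rem}\label{yasuda}
For a general weight, the sum over $j_o$ in the proof of Lemma \ref{orb} produces the factors $\LL^{a\theta}(\LL-1)/(\LL^a-1)$ of Batyrev's orbifold formula \cite{bat}. The class $E(\X,A,0)$ is the Hodge realization of Yasuda's stringy invariant of $(\X,D-A)$: our sum is his integral over twisted arcs, grouped by leading term. By \cite{ya}, this invariant is preserved by crepant proper birational maps, and it equals Batyrev's stringy class $E_{st}(X)$ when the pair is crepant birational to a klt variety $X$. Theorem \ref{main} does not use these facts.
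\end{rem}

\section{Toroidal models of relative Picard varieties}\label{models}

From now on $(\B,D)$ is a pair with a weight $A$, carrying a family of stable curves of genus $g$ which is smooth over $\B^\circ$. The main example is $\B=\Mb_g$, with $A=D$ its boundary.

Let $\Pic^d\to\B^\circ$ be the relative Picard variety, and let $\J\to\B$ be the generalized Jacobian. We write $\lambda$ for the determinant of the dual of $\Lie\J$.

\begin{defi}
A \emph{toroidal model} of $\Pic^d$ is a pair $(\X,D_\X)$ with a proper morphism $p:\X\to\B$ such that:
\begin{enumerate}
\item $\X^\circ=p^{-1}(\B^\circ)=\Pic^d$, and the gerbe $\alpha$ extends to $\X$;
\item the action by translations extends to an action of $\J$ on $\X$;
\item this action and the differential of $p$ give an exact sequence
\end{enumerate}
\begin{equation}\label{logtan}
0\to p^*\Lie\J\to T_\X(-\log D_\X)\to p^*T_\B(-\log D)\to0 .
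\end{equation}
\end{defi}

We do not require $p$ to be representable. Taking determinants in (\ref{logtan}) gives
\begin{equation}\label{canon}
K_\X+D_\X-p^*A=p^*(K_\B+\lambda+D-A).
\end{equation}

\begin{prop}\label{exist}
\begin{enumerate}
\item Every fine compactified universal Jacobian is a toroidal model over $\Mb_g$, and satisfies $p^*D=D_\X$.
\item For every $d$, Kirwan's partial desingularization $\X$ of $\Pb_{d,g}$ is a toroidal model over $\Mb_g$. The divisor $K_\X+D_\X-p^*D$ is the pullback of the canonical class of $\Pb_{d,g}$.
\item Toroidal models exist over every $\B$ and in every degree.
\end{enumerate}
\end{prop}

\begin{proof}
By \ref{picard}, the boundary of $\Mb_g$ pulls back to a reduced normal crossings divisor on $\mathcal T_d$, and the logarithmic differential is surjective. The Lie algebra of $T$ embeds in the span of the vector fields $x_e\partial_{x_e}-y_e\partial_{y_e}$. So the relative logarithmic tangent complex of $\mathcal T_d$ is a vector bundle of rank $g$.

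The action of $\J$ by tensor product maps $\Lie\J$ to this bundle. The map is an isomorphism on the locus of line bundles on stable curves. The complement of that locus has codimension two, so the map is an isomorphism everywhere. Hence (\ref{logtan}) is exact on $\mathcal T_d$, and (1) follows.

Kirwan's procedure \cite{kir,er} repeatedly blows up the locus where the stabilizer has maximal dimension and removes the unstable points. It ends with a smooth proper Deligne--Mumford stack, and it does not change $\Pic^d$. Since $T$ acts only on boundary coordinates, each centre is locally a boundary stratum, and the same property of the action holds after blowing up. Such blow-ups preserve the logarithmic tangent bundle. The procedure is canonical and commutes with smooth base change on $\Mb_g$, so the action of $\J$ lifts. The gerbe pulls back. The last assertion of (2) follows from (\ref{canon}), applied to $\X$ and to $\Pb_{d,g}$.

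For (3), pull back the model in (2) along $\B\to\Mb_g$, in the category of fine saturated log stacks. The result is proper and log smooth over $\B$. Resolve it by the functorial sequence of log blow-ups of \cite{it}. Both operations preserve the relative logarithmic tangent bundle, and the action lifts by functoriality.
\end{proof}

\begin{defi}
For a toroidal model $\X$ of $\Pic^d$ we put
$$E(d,w):=E(\X,p^*A,w).$$
\end{defi}

We will see that this does not depend on the model.

\section{N\'eron components and mapping tori}\label{neron}

Fix a toroidal model $\X$ of $\Pic^d$, and let $f:\Lambda\X\to\Lambda\B$ be the induced morphism. Fix a component $Z$ of $\Lambda\B$, a point $z=(x,\gamma,\ell,v)$ of $Z$, and an arc with leading term $z$. The arc defines a smooth curve $C_K$ over $K$.

Let $G_z$ be the identity component of the fixed subgroup $\J_x^\gamma$. These groups form a smooth group scheme $G_Z\to Z$. By (\ref{logtan}), the function $\nu$ takes on all of $f^{-1}(Z)$ the value
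$$\mu(Z):=\nu(Z)+\age(\gamma\,|\,\Lie\J_x).$$
Neither $G_Z$ nor $\mu(Z)$ depends on $d$ or on $\X$.

The Brauer group of $K$ is trivial, so the $K$-points of $\Pic^d$ over our arc are the line bundles $L$ of degree $d$ on $C_K$. As $p$ is proper, each of them is an arc in $\X$ and has a leading term $\lt(L)\in f^{-1}(z)$.

\begin{lem}\label{fibres}
The morphism $f$ is smooth. The connected components of $f^{-1}(z)$ are orbits of $G_z$ with finite stabilizers. Every point of $f^{-1}(z)$ has the form $\lt(L)$.
\end{lem}

\begin{proof}
Take $\tilde z\in f^{-1}(z)$, linearizing charts at the two points, and a sufficiently divisible $N$. In each chart substitute $x_b=s^{N\ell_b}u_b$ for the boundary coordinates, and keep the remaining coordinates $y$.

Then $p$ becomes a holomorphic map between the two spaces with coordinates $(s,u,y)$, defined near $(0,v,0)$ and preserving $s$. It commutes with the automorphisms
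$$(s,u,y)\mapsto(e^{-2\pi i/N}s,\ e^{2\pi i\ell}\gamma u,\ \gamma y),$$
which have finite order. At $s=0$, in the frames $u_b\partial_{u_b},\partial_y$, its differential is the logarithmic differential of $p$. So it is a submersion, and therefore it is equivariantly isomorphic to a projection near $(0,v,0)$.

The morphism $f$ is the induced map between the fixed loci in $s=0$. Thus $f$ is smooth, with relative tangent space $(\Lie\J_x)^\gamma$. It follows that the orbit maps of $G_z$ on $f^{-1}(z)$ are \'etale, which gives the second assertion. Finally, the chosen arc is an equivariant section over the $s$-disc. It lifts along the projection to an equivariant section through $\tilde z$.
\end{proof}

\subsection{The components of the fibres}

The loop of $z$ carries a bundle of genus $g$ surfaces. Its total space $Y$ is a closed oriented $3$-manifold. Let $\omega\in H^2(Y,\Z)$ be the first Chern class of the relative canonical bundle. Put
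$$\Phi:=\{c\in H^2(Y,\Z):\ c\in\Q\,\omega\text{ in }H^2(Y,\Q)\}.$$
Let $\Phi^d\subset\Phi$ be the finite set of classes of degree $d$ on the fibres. Note that $\Phi^0$ is the torsion subgroup of $H^2(Y,\Z)$. As $z$ varies, the sets $\Phi^d$ form a finite \'etale cover $Z^d\to Z$, possibly empty.

By \ref{arcs}, a point of $f^{-1}(z)$ gives a homotopy class of sections of $\Pic^d$ over the loop of $z$. So it gives a line bundle on $Y$, and hence a class in $H^2(Y,\Z)$. This class is locally constant on $f^{-1}(Z)$. At $\lt(L)$ it equals $c_1(L)$.

\begin{prop}\label{components}
This construction gives a bijection $\pi_0(f^{-1}(z))\to\Phi^d$.
\end{prop}

\begin{proof}
Let $\cC$ be a regular model of $C_K$ over a small closed disc. It has boundary $Y$, and it retracts onto its special fibre $\cC_0$. Consider the exact sequence
\begin{equation}\label{plumb}
H^1(\cC)\to H^1(Y)\to H_2(\cC_0)\xrightarrow{\,Q\,}H^2(\cC_0)\to H^2(Y)\to H_1(\cC_0).
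\end{equation}
Here $Q$ is the intersection matrix, which has corank one. The group $H_1(\cC_0)$ is torsion-free. So $\operatorname{coker}Q$ is a saturated subgroup of $H^2(Y,\Z)$ of rank one. It contains $\omega$, hence it equals $\Phi$. Line bundles on $C_K$ extend to $\cC$, and every multidegree occurs on $\cC$. By Lemma \ref{fibres}, the image of our map is therefore $\Phi^d$.

For injectivity we use the following observation. The stable model of $C_K$ over the $s$-disc has rational singularities, and one of its resolutions dominates $\cC$. So any $\xi\in H^1(\cC,\mathcal O)$ induces an equivariant section $\xi'$ of $\Lie\J$ over the $s$-disc. Then $\xi'(0)\in\Lie G_z$, and
\begin{equation}\label{exp}
\lt\big(L\otimes\exp(r\xi)\big)=\exp(r\xi'(0))\cdot\lt(L)\qquad(r\in\mathbb R).
\end{equation}

Now suppose that $L$ and $L'$ have the same Chern class on $Y$. By (\ref{plumb}), after twisting by components of $\cC_0$, the bundle $L'\otimes L^{-1}$ extends to $\cC$ with trivial Chern class. So it has the form $\exp\xi$. By (\ref{exp}), $\lt(L)$ and $\lt(L')$ lie in the same component.
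\end{proof}

\begin{rem}
By Raynaud's theorem \cite[9.6]{blr}, $\Phi^0$ is the component group of the N\'eron model of the Jacobian of $C_K$. So leading terms recover N\'eron components in every degree and for every reduction type, although the stack $\Pb_{d,g}$ itself does not.
\end{rem}

\subsection{The holonomy of the gerbe}

A loop $\psi$ in $Z$ based at $z$ gives a $2$-torus in $\B^\circ$, and so a surface bundle $W$ over the torus. The $4$-manifold $W$ is also a bundle over the circle, with fibre $Y$ and monodromy $\psi$. We again write $\omega\in H^2(W,\Z)$ for the relative canonical class.

Suppose that $\psi$ lifts to a loop in $\Lambda\X$, based in the component $c\in\Phi^d$. The lift gives a section of $\Pic^d$ over the torus. This section comes from a continuous family of line bundles, because the obstruction lies in $H^3$ of the torus. Let $\tilde c\in H^2(W,\Z)$ be its Chern class, so that $\tilde c|_Y=c$.

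The Deligne pairing of this family with the canonical bundle has degree $\tilde c\cdot\omega$. By the definition of $\alpha$, and with a suitable orientation convention, the holonomy of $\cL^w$ along the lifted loop is
\begin{equation}\label{hol}
\exp\Big(2\pi i\,w\,\frac{\tilde c\cdot\omega}{2g-2}\Big).
\end{equation}

Let $e$ be the least positive degree of an element of $\Phi$. Modulo torsion, $\omega|_Y$ is $(2g-2)/e$ times a primitive class. By Poincar\'e duality on $Y$,
\begin{equation}\label{index}
H^1(Y,\Z)\cdot\omega=\frac{2g-2}{e}\,\Z .
\end{equation}

\begin{lem}\label{trivial}
If $e\mid w$, then $\cL^w$ is trivial on every component of $f^{-1}(z)$. If $e\nmid w$, then its pullback to $G_z$ under any orbit map is nontrivial.
\end{lem}

\begin{proof}
For a loop inside the fibre we have $W=Y\times S^1$. Then $\tilde c=c+\eta\times u$, where $\eta\in H^1(Y,\Z)$ and $u$ generates $H^1(S^1,\Z)$. Hence $\tilde c\cdot\omega=\pm\,\eta\cdot\omega$, and the first assertion follows from (\ref{hol}) and (\ref{index}).

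For the second, it is enough to realize every $\eta$, up to sign, by a loop in $G_z$. The class pulled back from the base circle of $Y$ maps in (\ref{plumb}) to the special fibre, which spans the kernel of $Q$ over $\mathbb R$. So $\eta$ agrees on the smooth fibres with some $\eta'\in H^1(\cC,\mathbb R)$. Let $\xi$ be the image of $2\pi i\eta'$ in $H^1(\cC,\mathcal O)$. On the smooth fibres $\exp(r\xi)$ is the flat bundle with monodromy $\exp(2\pi ir\eta)$. For $0\le r\le1$ these bundles form a closed loop with class $\pm\eta\times u$. By (\ref{exp}), the corresponding leading terms trace the orbit of a loop in $G_z$.
\end{proof}

By Proposition \ref{components}, $f^{-1}(Z)\to Z$ factors through a smooth surjection $f^{-1}(Z)\to Z^d$ with connected fibres. If $e\mid w$, then $\cL^w$ descends to $Z^d$, and we denote by $V_{d,w}$ its direct image on $Z$. If $e\nmid w$, we put $V_{d,w}:=0$. In both cases $V_{d,w}$ has finite monodromy.

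\begin{prop}\label{formula}
We have
$$E(d,w)=\sum_{Z\in\pi_0(\Lambda\B)}\LL^{\mu(Z)}\,[G_Z,V_{d,w}].$$
\end{prop}

\begin{proof}
We must show that $[f^{-1}(Z),\cL^w]=[G_Z,V_{d,w}]$.

A nontrivial local system of rank one on a connected commutative Lie group has no cohomology. So both sides vanish if $e\nmid w$, by Lemmas \ref{fibres} and \ref{trivial}.

Let $e\mid w$. An \'etale local section of $f^{-1}(Z)\to Z^d$ gives orbit maps from $G_Z$. These induce isomorphisms on the rational compactly supported cohomology of the fibres. The isomorphisms do not depend on the section, because a connected group acts trivially on its own cohomology. After stratifying $Z$, we conclude that $f^{-1}(Z)$ and $G_Z\times_ZZ^d$ define the same variations of mixed Hodge structure over $Z^d$. Now tensor with $\cL^w$ and use \ref{hodge}.
\end{proof}

\section{Duality on surface bundles over the torus}\label{duality}

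We now compute the trace of a loop $\psi$ on $V_{d,w}$. Let $W$ be as above. Let $\Pi\subset\widetilde\Phi\subset H^2(W,\Z)$ be the preimages of $\Phi^0\subset\Phi$ under restriction to $Y$. The group $\widetilde\Phi/\Pi$ is infinite cyclic, since it embeds in $\Phi/\Phi^0$ and contains $\omega$.

Choose $\kappa\in\widetilde\Phi$ which generates this quotient and has positive degree $q$ on the fibres. Note that $e\mid q$.

\begin{lem}\label{lattice}
With this notation:
\begin{enumerate}
\item $\Pi\cdot\omega=\frac{2g-2}{q}\,\Z$, and $q$ divides $g-1$;
\item $\kappa\cdot\omega=\frac{g-1}{q}\,\kappa^2$;
\item if $\kappa^2$ is odd, then $(g-1)/q$ is odd.
\end{enumerate}
\end{lem}

\begin{proof}
Let $i:Y\to W$ be the inclusion. By the Wang sequence, $\Pi\otimes\Q$ is the image of the Gysin map $i_!$ on $H^1(Y,\Q)$. We have $i_!\eta\cdot c=\eta\cdot c|_Y$. So Poincar\'e duality on $Y$ shows that $\Pi\otimes\Q$ is its own orthogonal complement. In particular $W$ has signature zero.

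The subgroup $\Pi$ is saturated and the intersection form is unimodular. Hence
$$H^2(W,\Z)/\Pi\cong\operatorname{Hom}(\Pi,\Z).$$
As $\widetilde\Phi$ is saturated, $\kappa$ is primitive in this group. That is, $\kappa\cdot\Pi=\Z$.

The tangent bundle of $W$ is the sum of the vertical tangent bundle and a trivial bundle. By the signature theorem, $\omega^2=p_1(W)=0$. By Wu's formula, $c^2\equiv c\cdot\omega$ modulo $2$ for every class $c$.

Write $\omega=m\kappa+b$, with $m=(2g-2)/q$ and $b\in\Pi$. Then $\Pi\cdot\omega=m\Z$. All classes in $\Pi$ have square zero, so $m$ is even by Wu's formula. This proves (1).

From $0=\omega^2=m^2\kappa^2+2m\,\kappa\cdot b$ we get
$$\kappa\cdot\omega=m\kappa^2+\kappa\cdot b=\frac m2\,\kappa^2,$$
which is (2). Wu's formula for $\kappa$ then gives (3).
\end{proof}

\begin{prop}\label{trace}
Let $\delta=\delta(d,w)$ and $\epsilon=\epsilon(d,w)$ be as in (\ref{inv}). Then
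$$\tr(\psi\,|\,V_{d,w})=
\begin{cases}(-1)^{\epsilon\kappa^2}\,\big|(\Phi^0)^\psi\big|&\text{if }q\mid\delta,\\[2pt]
0&\text{otherwise.}\end{cases}$$
\end{prop}

\begin{proof}
Since $q\mid g-1$, the condition $q\mid\delta$ means that $q$ divides both $d$ and $w$. If $e\nmid w$, both sides are zero. So assume that $e\mid w$.

The trace is a sum over the components $c\in\Phi^d$ fixed by $\psi$. For such a $c$, the loop $\psi$ lifts to $\Lambda\X$ up to homotopy, and the contribution of $c$ is (\ref{hol}). By the Wang sequence, the fixed classes are the restrictions of the classes $\tilde c\in\widetilde\Phi$ of degree $d$. Two lifts of the same $c$ differ by an element of $i_!H^1(Y,\Z)$. By (\ref{index}), we may therefore use any lift in (\ref{hol}).

If $q\nmid d$ there are no fixed classes, and the trace is zero. If $q\mid d$, the lifts form the coset $\frac dq\kappa+\Pi$, and the trace is
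$$\exp\Big(2\pi i\,\frac{wd}{q}\,\frac{\kappa\cdot\omega}{2g-2}\Big)\sum_{b\in(\Phi^0)^\psi}\exp\Big(2\pi i\,w\,\frac{\tilde b\cdot\omega}{2g-2}\Big),$$
where $\tilde b\in\Pi$ lifts $b$. The summand is a character of $(\Phi^0)^\psi$. By Lemma \ref{lattice}(1), this character is trivial exactly when $q\mid w$. So the sum is $|(\Phi^0)^\psi|$ if $q\mid w$, and zero otherwise.

Suppose that $q\mid w$. By Lemma \ref{lattice}(2), the first factor is $(-1)^{\kappa^2dw/q^2}$. If $\kappa^2$ is odd, then $\delta/q$ and $(g-1)/\delta$ are odd by Lemma \ref{lattice}(3), and so $dw/q^2\equiv\epsilon$ modulo $2$. Hence the first factor is $(-1)^{\epsilon\kappa^2}$ in all cases.
\end{proof}

\section{Mirror symmetry for compactified Picard stacks}

\begin{teo}\label{main}
Let $(\B,D)$ be a pair with a weight $A$, carrying a family of stable curves of genus $g\ge2$ which is smooth over $\B^\circ$. Then $E(d,w)$ does not depend on the toroidal model, and it depends on $(d,w)$ only through $\delta(d,w)$ and $\epsilon(d,w)$. In particular $E(d,w)=E(w,d)$.
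\end{teo}

\begin{proof}
The data $q$, $\kappa$ and $\Phi^0$ in Proposition \ref{trace} depend only on $Z$ and $\psi$. A local system with finite monodromy is determined by its character. So, on each $Z$, the isomorphism class of $V_{d,w}$ depends only on $\delta$ and $\epsilon$. We conclude by Proposition \ref{formula}.
\end{proof}

\subsection{Fine compactified universal Jacobians}

\begin{cor}\label{CR}
Let $g,n\ge0$ with $2g-2+n>0$. Let $\X$ and $\X'$ be fine compactified universal Jacobians over $\Mb_{g,n}$, of any two degrees. Then there are isomorphisms of Hodge structures
$$H^k_{CR}(\X)\cong H^k_{CR}(\X')\qquad\text{for all }k\in\Q .$$
\end{cor}

\begin{proof}
Let $n=0$. Then both degrees satisfy $\gcd(d-g+1,2g-2)=1$ (see \cite[\S1.2]{ppsw}). So $\delta(d,0)=1$ and $\epsilon(d,0)=0$ for both. By Proposition \ref{exist}(1), Lemma \ref{orb} and Theorem \ref{main}, the class
$$\sum_{S,\,i}(-1)^i\,[H^i(S,\Q)]\,\LL^{\age S}$$
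is the same for $\X$ and $\X'$. Here we may use rational coefficients, since extension of scalars to $F$ is injective on Grothendieck groups.

Separate the terms according to the fractional part of the age. Within each group, purity shows that the weight determines both the Chen--Ruan degree and the sign. Since polarizable pure Hodge structures are semisimple, the assertion follows.

For $n\ge1$ the assertion is a consequence of Yasuda's theorem. Twisting by the first marking identifies the two stacks over $\mathcal M_{g,n}$, compatibly with the action of $\J$. The proof of Proposition \ref{exist}(1) applies to pointed curves, so this birational map is crepant by (\ref{canon}). By Remark \ref{yasuda} the two classes agree, and we conclude as before.
\end{proof}

\begin{rem}
For $n=0$ the proof matches the twisted sectors lying over each component of $I\Mb_g$ separately. We make no claim on products. Already the ordinary cohomology rings can differ \cite{bmsy}.
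\end{rem}

\subsection{Arbitrary degrees over $\Mb_g$}

Here $\B=\Mb_g$ and $A=D$. Let $E_{CR}$ be the common class of the Chen--Ruan cohomology of the fine compactified universal Jacobians. One such Jacobian is $\Pb_{g,g}$. Theorem \ref{main} gives at once:

\begin{cor}\label{twist}
If $\gcd(d,w,g-1)=1$ and $dw(g-1)$ is even, then $E(d,w)=E_{CR}$. In particular $E(d,g)=E_{CR}$ for every $d$.
\end{cor}

For example, when $g$ is even the stack $\Pb_{1,g}$ is not Deligne--Mumford, and yet its untwisted stringy class is $E_{CR}$. We now show that both $\delta$ and $\epsilon$ matter.

\begin{prop}\label{sharp}
\begin{enumerate}
\item If $\delta\mid\delta'$ are distinct positive divisors of $g-1$, then $E(\delta,0)\ne E(\delta',0)$. Hence $E(d,0)=E_{CR}$ if and only if $\gcd(d,g-1)=1$.
\item If $g$ is even, then $E(1,1)\ne E(1,0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U$ be the virtual local system $V_{\delta',0}-V_{\delta,0}$ in case (1), and $V_{1,0}-V_{1,1}$ in case (2). By Proposition \ref{trace}, its character is nonnegative on every $Z$. If the character is not identically zero, then $U$ contains the trivial representation with positive multiplicity. In that case the term of highest weight in $[G_Z,U]$ is a positive multiple of $\LL^{\dim G_Z}$. So the terms of highest weight in $\sum_Z\LL^{\mu(Z)}[G_Z,U]$ cannot cancel, and it is enough to find one $Z$ on which $U\ne0$.

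We use points $z=(C,\gamma)$ with $C$ smooth. For these, $f^{-1}(z)$ is the fixed locus $\Pic^d(C)^\gamma$.

(1) Let $C$ be a connected cyclic \'etale cover of degree $\delta'$ of a curve of genus $1+(g-1)/\delta'$, and let $\gamma$ generate the Galois group. Invariant line bundles descend, because the group is cyclic. So the fixed locus is nonempty exactly when $\delta'\mid d$. Thus $V_{\delta,0}=0$ and $V_{\delta',0}\ne0$.

(2) Let $C$ be the curve $y^2=h(x^2)$, with $h$ general of degree $g+1$. Let $\gamma$ be the hyperelliptic involution, and let $\psi$ be the loop given by the automorphism $\sigma:(x,y)\mapsto(-x,y)$.

Choose one Weierstrass point from each $\sigma$-orbit. The sum of these $g+1$ points is linearly equivalent to the sum of the other $g+1$. Subtracting $g/2$ times the hyperelliptic class, we get a line bundle $L$ of degree one whose class is fixed by $\gamma$ and $\sigma$.

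All orbits of $\langle\gamma,\sigma\rangle\cong(\Z/2)^2$ on $C$ have even size, so $L$ cannot be linearized. Hence the lifts of $\gamma$ and $\sigma$ to $L$ anticommute, and the corresponding holonomy of $\cL$ is $-1$. Therefore $\tr(\psi\,|\,V_{1,1})\ne\tr(\psi\,|\,V_{1,0})$.
\end{proof}

\subsection{Arbitrary families of curves}

Let $B$ be a normal variety, and let $B^\circ\subset B$ be a smooth dense open subset carrying a family of smooth curves of genus $g\ge2$. For every $d$, the canonical bundle of $\Pic^d$ is naturally the pullback of $K_{B^\circ}+\lambda$.

Fix a $\Q$-line bundle $H$ on $B$ which extends $K_{B^\circ}+\lambda$. An \emph{$H$-model} of $\Pic^d$ is a klt variety $X$, proper over $B$ and equal to $\Pic^d$ over $B^\circ$, on which this identification extends to an isomorphism between $K_X$ and the pullback of $H$.

\begin{cor}\label{klt}
Let $X$ and $X'$ be $H$-models of $\Pic^d$ and $\Pic^{d'}$. If $\gcd(d,g-1)=\gcd(d',g-1)$, then $E_{st}(X)=E_{st}(X')$. If moreover $X$ and $X'$ are smooth and proper, their rational cohomology groups are isomorphic Hodge structures.
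\end{cor}

\begin{proof}
Normalize $B\times\Mb_g$ in $B^\circ$ and resolve singularities. We get a pair $(\B,D)$, proper over $B$, with $\B^\circ=B^\circ$, over which the family extends as a family of stable curves. Define $A$ by writing the pullback of $H$ as $K_\B+\lambda+D-A$.

Let $\X$ be a toroidal model of $\Pic^d$ over $\B$. By (\ref{canon}), the pair $(\X,D_\X-p^*A)$ is crepant birational to $X$. Since $X$ is klt, all coefficients of $A$ along $D$ are positive. By Remark \ref{yasuda} we have $E_{st}(X)=E(d,0)$. In the same way $E_{st}(X')=E(d',0)$, for the same weight $A$. Now apply Theorem \ref{main}. The last assertion follows by purity and semisimplicity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bmsy} Y. Bae, D. Maulik, J. Shen, Q. Yin, \emph{The intrinsic cohomology ring of the universal compactified Jacobian over the moduli space of stable curves}, preprint (2025).

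\bibitem{bat} V. Batyrev, \emph{Non-Archimedean integrals and stringy Euler numbers of log-terminal pairs}, J. Eur. Math. Soc. 1 (1999).

\bibitem{bfv} G. Bini, C. Fontanari, F. Viviani, \emph{On the birational geometry of the universal Picard variety}, Int. Math. Res. Not. (2012).

\bibitem{blr} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{cap} L. Caporaso, \emph{A compactification of the universal Picard variety over the moduli space of stable curves}, J. Amer. Math. Soc. 7 (1994).

\bibitem{capneron} L. Caporaso, \emph{N\'eron models and compactified Picard schemes over the moduli stack of stable curves}, Amer. J. Math. 130 (2008).

\bibitem{cow} F. Carocci, G. Orecchia, D. Wyss, \emph{BPS invariants from $p$-adic integrals}, Compos. Math. 160 (2024).

\bibitem{cmkv} S. Casalaina-Martin, J. Kass, F. Viviani, \emph{The local structure of compactified Jacobians}, Proc. Lond. Math. Soc. 110 (2015).

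\bibitem{er} D. Edidin, D. Rydh, \emph{Canonical reduction of stabilizers for Artin stacks with good moduli spaces}, Duke Math. J. 170 (2021).

\bibitem{ep} E. Esteves, M. Pacini, \emph{Semistable modifications of families of curves and compactified Jacobians}, Ark. Mat. 54 (2016).

\bibitem{fpv} M. Fava, N. Pagani, F. Viviani, \emph{A complete classification of modular compactifications of the universal Jacobian}, arXiv:2603.05455.

\bibitem{gwz} M. Groechenig, D. Wyss, P. Ziegler, \emph{Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration}, Invent. Math. 221 (2020).

\bibitem{ht} T. Hausel, M. Thaddeus, \emph{Mirror symmetry, Langlands duality, and the Hitchin system}, Invent. Math. 153 (2003).

\bibitem{it} L. Illusie, M. Temkin, \emph{Gabber's modification theorem (absolute case)}, Expos\'e VIII, Ast\'erisque 363--364 (2014).

\bibitem{kir} F. Kirwan, \emph{Partial desingularisations of quotients of nonsingular varieties and their Betti numbers}, Ann. of Math. 122 (1985).

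\bibitem{li} S. Lichtenbaum, \emph{Duality theorems for curves over $p$-adic fields}, Invent. Math. 7 (1969).

\bibitem{lw} F. Loeser, D. Wyss, \emph{Motivic integration on the Hitchin fibration}, Algebr. Geom. 8 (2021).

\bibitem{melo} M. Melo, \emph{Compactified Picard stacks over $\Mb_g$}, Math. Z. 263 (2009).

\bibitem{msv} L. Migliorini, V. Shende, F. Viviani, \emph{A support theorem for Hilbert schemes of planar curves, II}, Compos. Math. 157 (2021).

\bibitem{pt} T. P\u adurariu, Y. Toda, \emph{Quasi-BPS categories for Higgs bundles}, preprint (2024).

\bibitem{ppsw} R. Pandharipande, D. Petersen, J. Schmitt, S. Wood, \emph{Universal compactified Jacobians: cohomological invariance and boundary combinatorics}, with an appendix by J. Feusi and Q. Yin, arXiv:2604.18377, version of July 2026.

\bibitem{ps} B. Poonen, M. Stoll, \emph{The Cassels--Tate pairing on polarized abelian varieties}, Ann. of Math. 150 (1999).

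\bibitem{saito} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem{wu} Y. Wu, \emph{Support theorem of universal compactified Jacobians}, arXiv:2605.03097.

\bibitem{ya} T. Yasuda, \emph{Motivic integration over Deligne--Mumford stacks}, Adv. Math. 207 (2006).

\end{thebibliography}

\end{document}
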